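# Near-optimal rate list recovery and extraction via folded Parvaresh-Vardy codes

Claude

*Autonomous unpublished manuscript*

**Abstract**

Parvaresh-Vardy codes encode a polynomial by evaluating it together with several of its powers modulo an irreducible polynomial. They can be list recovered from exponentially large lists, which makes them a basic tool for building expanders and extractors, but their rate is polynomially small. We study a folded version in which only $O(\log n)$ powers of an $n$-bit message are written down. For every $k\ge\log n$ we obtain codes of rate $\Omega(1/\log n)$, with symbols of $O(k\log n)$ bits, in which a typical symbol retains a $1-\alpha$ fraction of the entropy of any set of $2^k$ messages. The same codes give explicit lossless expanders of degree $O(n/\varepsilon)$, removing a factor of $k$ from the degree obtained by Guruswami, Umans and Vadhan.

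Our main consequence is an explicit strong extractor, for every min-entropy $k$ and any constant error, with seed length $\log n+O(\log\log n)$ and output length $(1-\alpha)k$. For $k\le n/2$ the seed must have at least $\log n-O(1)$ bits. The analysis rests on counting the zeros of a determinant, with multiplicity.

## 1 Introduction

Suppose an $n$-bit message is encoded as $D$ symbols of $r$ bits each, and the receiver learns only a list of $\ell$ candidates for each symbol. In *list recovery* we want few messages to be consistent with these lists. Equivalently, every large set of messages should take many different values at a typical position. There is a simple limit on the block length. If $Dr\le n-k$, then some $2^k$ messages share their entire encoding. So a code with $O(k)$-bit symbols that separates sets of size $2^k$ needs $D=\Omega(n/k)$ when $k\le n/2$. We ask how closely explicit codes can approach this limit when $k$ is large.

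### 1.1 Background

For small lists the question is well understood. Folded Reed-Solomon codes [13] and derivative codes [15] achieve the optimal trade-off between rate and error fraction, and their output lists have size independent of the block length [18, 7, 5]. These bounds need the number of field elements in a symbol to exceed $\ell$. The original algorithm of [13] needs only about $\log\ell$ field elements, but its output list has size $n^{\Theta(\log \ell)}$. The recent capacity-achieving decoders for ordinary Reed-Solomon codes [6, 16] also concern bounded $\ell$.

Lists of size exponential in the symbol length are usually discussed in the language of pseudorandomness. Logarithms are to base 2, and a *$k$-source* is a distribution in which every probability is at most $2^{-k}$.

**Definition 1.** Let $C=(C_1,\dots,C_D)$, where $C_i:\{0,1\}^n\to\{0,1\}^r$. We call $D$ the *degree* and $\log D$ the *seed length*.

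- $C$ is a *$(2^k,\varepsilon)$-lossless expander* if $\sum_i|C_i(A)|\ge(1-\varepsilon)D|A|$ for every set $A$ of size at most $2^k$.
- $C$ is a *$(k\to k',\varepsilon)$-condenser* if, for every $k$-source $W$, the statistical distance from $C_i(W)$ to the nearest $k'$-source is at most $\varepsilon$ on average over $i$.
- $C$ is a *strong $(k,\varepsilon)$-extractor* if it is a $(k\to r,\varepsilon)$-condenser.

We call $C$ *explicit* if $C_i(x)$ is computable from $i$ and $x$ in deterministic polynomial time.

Guruswami, Umans and Vadhan [14] showed that Parvaresh-Vardy codes [21] are lossless expanders with $D=O((nk/\varepsilon)^{1+1/\beta})$ and $r=(1+\beta)k+O(\log D)$. Kalev and Ta-Shma [17] obtained comparable parameters from derivative codes. In both constructions the degree is at least $nk$, even if symbols of $k\log n$ bits are allowed.

An extractor with constant error needs seed length $\log(n-k)-O(1)$, and a random function attains this [20, 22]. Explicit extractors with seed length $O(\log n)$ and output $\Omega(k)$ exist for all $k$ [19, 14, 11, 10, 25]. The constant in front of $\log n$ matters, because applications typically run through all $D$ seeds. Achieving $\log n+O(1)$ with output $\Omega(k)$ is a standard open problem [27, Chapter 6]. The leading constant 1 was known in the following cases.

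- For $k=\Omega(n)$, Ta-Shma, Zuckerman and Safra [26] achieved $\log n+O(\log\log n)$, and Zuckerman [29] achieved $\log n+O(1)$. See [28] for small errors in the high-entropy regime.
- For $k=n^{o(1)}$, the bound $\log n+O(\log k)$ of [14] suffices.
- For general $k$, Shaltiel and Umans [23] achieved $(1+\beta)\log n$, but with output only $k^{\delta}$ for a small $\delta$ depending on $\beta$.

To our knowledge, for $k=\sqrt n$ no explicit extractor combined seed length $(1+o(1))\log n$ with output $\Omega(k)$.

### 1.2 This work

We introduce *folded Parvaresh-Vardy codes*, defined in Section 2. In Corollaries 4 and 5 we show that, with symbols of $O((k+\log n)\log n)$ bits, they are lossless expanders of degree $O(n)$ and $(k\to(1-\alpha)k,\varepsilon)$-condensers of degree $O(n/k)$. Here $\alpha,\varepsilon>0$ are arbitrary constants.

Our main result, Theorem 12, is an explicit strong extractor with

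$$\text{seed length } \log n+O(\log\log n)\qquad\text{and output length }(1-\alpha)k,$$

for all $k$ above a constant. This determines the leading term of the explicit seed length throughout the range $k\le n/2$. We do not reach the optimal additive term $O(1)$.

**Motivation.** Each half of the construction supplies something the other lacks. Folding lets one field element stand in for many variables, which is why folded Reed-Solomon codes have high rate [13]. But a shift corresponds to a $q$'th power, so telling $2^k$ messages apart may require degree about $q$ in each variable. Parvaresh-Vardy codes can use repeated squares, for which multilinear polynomials suffice, but they write down every square. We write down only the first $\log q$ squares and obtain all the others by shifting.

The analysis forms the matrix of multilinear monomials in these variables, with one row for each message in a set. Modulo an irreducible polynomial this is a Vandermonde matrix, so its determinant is nonzero. Messages that share a symbol force the determinant to vanish at many points, and larger groups force a higher order of vanishing. This is a form of the determinant method [2], close in spirit to the Wronskian argument for subspace designs [12] and to the method of multiplicities [10]. We then shorten the symbols to $O(k)$ bits at a polylogarithmic cost in degree, and finish with the extractor of [29].

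## 2 Folded Parvaresh-Vardy codes

Given $n$, let $b\ge2$ be least such that $q=2^b$ satisfies $b(q-1)\ge n$. Then $qb=O(n)$ and $b=\Theta(\log n)$. Let $\gamma$ generate $\mathbb F_q^*$, and put $E(X)=X^{q-1}-\gamma$. As shown in [13], $E$ is irreducible over $\mathbb F_q$, and

$$f(\gamma X)\equiv f(X)^q \pmod{E}\qquad\text{for all } f\in\mathbb F_q[X]. \tag{1}$$

We embed $\{0,1\}^n$ linearly in the polynomials of degree less than $q-1$, which we identify with the field $\mathbb K=\mathbb F_q[X]/(E)$.

Let $k\le n$, $t\le b$ and $D$ be positive integers, and set $m=\lceil k/b\rceil\le q-1$. Let $\mathbb F=\mathbb F_{q^c}$ with $c$ least such that $q^c>2mD$. Each coset of $\mathbb F_q^*$ in $\mathbb F^*$ contains at least $(q-1)/(2m)$ disjoint progressions of length $m$ and ratio $\gamma$. So we can fix $a_1,\dots,a_D\in\mathbb F^*$ for which the sets

$$Z_i=\{a_i\gamma^l:0\le l<m\}$$

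are disjoint and have $m$ elements each.

**Definition 2** (Folded Parvaresh-Vardy code). Let $J$ be the set of multiples of $t$ in $\{0,\dots,b-1\}$. For a message $f$ and $j\in J$, let $f_j=f^{2^j}\bmod E$. The $i$'th symbol of the encoding of $f$ is

$$C_i(f)=\big(f_j(a_i\gamma^l)\ :\ j\in J,\ 0\le l<2m\big). \tag{2}$$

*Remark 1.* For $t=b$ this is a folded Reed-Solomon code evaluated in an extension field. Our main case is $t=1$. The encoding is $\mathbb F_2$-linear, as in the variant of [14] considered in [8].

Since $mb\le k+b$ and $cb=O(\log(nD))$, the symbol length is

$$r=2m\lceil b/t\rceil\, cb=O\!\left(\frac{(k+\log n)\log(nD)}{t}\right). \tag{3}$$

The code is explicit. The generator $\gamma$ can be found by exhaustive search, and fields of characteristic 2 can be constructed deterministically. As coset representatives we may take the vectors in $\mathbb F_q^c$ whose first nonzero coordinate is 1.

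The next lemma shows that a symbol gives access to $k$ successive squares of the message.

**Lemma 1.** *Let $\Delta=2^{t-1}q$. For each message $f$ there are polynomials $g_{f,0},\dots,g_{f,k-1}\in\mathbb F_q[X]$ of degree at most $\Delta$ such that $g_{f,u}\equiv f^{2^u}\pmod E$. Moreover, $C_i(f)$ determines $g_{f,u}(z)$ for all $u<k$ and $z\in Z_i$.*

*Proof.* Write $u=lb+j+e$ with $0\le l<m$, $j\in J$ and $0\le e<t$. Set

$$g_{f,u}(X)=f_j(\gamma^lX)^{2^e}.$$

The degree bound is immediate, and the congruence follows from (1). For $z=a_i\gamma^{l'}$ with $l'<m$, we have $g_{f,u}(z)=f_j(a_i\gamma^{l+l'})^{2^e}$ and $l+l'<2m$. □

## 3 List recovery of folded Parvaresh-Vardy codes

We first prove a general bound on collisions between polynomial curves, which will be used again in Section 4. We then apply it to the code.

### 3.1 A determinant bound

Let $A$ be a finite set. Suppose each $a\in A$ has a vector $g_a=(g_{a,u})_{u\in U}$ of polynomials over a field $\mathbb F$, where $|U|=\kappa$. Call this family *separating* if the matrix

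$$\Big(\prod_{u\in S}g_{a,u}(X)\Big)_{a\in A,\ S\subseteq U} \tag{4}$$

has rank $|A|$ over $\mathbb F(X)$.

For $z\in\mathbb F$, divide $A$ into classes according to the value of $g_a(z)$. Let $N_z$ be the number of classes, and let $s_z(a)$ be the size of the class containing $a$. We write $H$ for the binary entropy function.

**Lemma 2.** *Suppose the family is separating and all its polynomials have degree at most $\Delta$. Then for every nonempty finite $Z\subseteq\mathbb F$,*

$$\sum_{z\in Z}\big(|A|-N_z\big)\le\Delta\kappa|A|. \tag{5}$$

*If $\Delta/|Z|\le\rho\le1/2$, then also, for uniform $z\in Z$ and $a\in A$,*

$$\mathbb E\big[\log s_z(a)\big]\le\kappa\,H(\rho). \tag{6}$$

*Proof.* Choose a nonsingular $|A|\times|A|$ submatrix $M$ of (4). Its determinant has degree at most $\Delta\kappa|A|$. For $1\le s\le2^\kappa$, let $w(s)$ be the least possible total size of $s$ distinct subsets of $U$. We claim that $\det M$ vanishes at $z$ to order at least $\sum_B w(|B|)$, where $B$ runs over the classes at $z$.

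Fix a class $B$, with common value $v\in\mathbb F^U$. For $a\in B$ write $g_{a,u}=v_u+(X-z)p_{a,u}$, where $p_{a,u}$ is a polynomial. Then

$$\prod_{u\in S}g_{a,u}=\sum_{T\subseteq S}\Big(\prod_{u\in T}p_{a,u}\Big)(X-z)^{|T|}\Big(\prod_{u\in S\setminus T}v_u\Big).$$

So the rows of $M$ indexed by $B$ form a product of three polynomial matrices. The middle one is diagonal, with entries $(X-z)^{|T|}$ for $T\subseteq U$. By the Cauchy-Binet formula, every $|B|\times|B|$ minor of these rows is divisible by $(X-z)^{w(|B|)}$. Laplace expansion along the blocks of rows proves the claim.

Comparing zeros with degree, we get

$$\sum_{z\in Z}\ \sum_{B}w(|B|)\le\Delta\kappa|A|. \tag{7}$$

Since $w(s)\ge s-1$, this gives (5).

For (6), put $\theta(s)=w(s)/(s\kappa)$. A uniform member of a family of $s$ sets attaining $w(s)$ has entropy $\log s$ and expected size $\theta(s)\kappa$. Subadditivity of entropy and concavity of $H$ therefore give $\log s\le\kappa H(\theta(s))$. Inequality (7) says that

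$$\mathbb E\big[\theta(s_z(a))\big]\le\Delta/|Z|\le\rho.$$

Now (6) follows from Jensen's inequality and the monotonicity of $H$ on $[0,1/2]$. □

### 3.2 Expanding and condensing

**Theorem 3.** *Let $C$ be the code of Definition 2, and let $\tau=2^{t-1}qb=O(2^tn)$. Every nonempty set $A$ of at most $2^k$ messages satisfies*

$$\frac1D\sum_{i=1}^D|C_i(A)|\ge\Big(1-\frac{\tau}{D}\Big)|A|. \tag{8}$$

*If $\tau/(kD)\le\rho\le1/2$, then also, for uniform $i$ and uniform $f\in A$,*

$$\mathbb E\Big[\log\big|\{f'\in A:C_i(f')=C_i(f)\}\big|\Big]\le k\,H(\rho). \tag{9}$$

*Proof.* Take the polynomials of Lemma 1, so that $\kappa=k$. Modulo $E$, the column of (4) indexed by $S$ has entries $f^e$, where $e=\sum_{u\in S}2^u$. Every exponent $0\le e<2^k$ occurs. The messages are distinct elements of $\mathbb K$, so the columns with $e<|A|$ form a nonsingular Vandermonde matrix over $\mathbb K$. The corresponding minor of (4) is thus a nonzero polynomial, and the family is separating.

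Apply Lemma 2 with $Z=\bigcup_iZ_i$, which has $mD$ elements. If $z\in Z_i$, then messages with the same $i$'th symbol lie in the same class at $z$. Hence $|C_i(A)|\ge N_z$, and the set in (9) has size at most $s_z(f)$. Since $k/m\le b$, inequalities (5) and (6) give (8) and (9). □

Taking $D=\lceil\tau/\varepsilon\rceil$, with $t=1$ or $t=\lceil\beta b\rceil$, and using (3), we get the following.

**Corollary 4.** *For all $k\le n$ and $\varepsilon\in(0,1)$ there is an explicit $(2^k,\varepsilon)$-lossless expander with*

$$D=O(n/\varepsilon),\qquad r=O\big((k+\log n)\log(n/\varepsilon)\big).$$

*For $\beta\in(0,1]$ and $\varepsilon\ge1/\mathrm{poly}(n)$ there is also one with $D=O(n^{1+\beta}/\varepsilon)$ and $r=O((k+\log n)/\beta)$.*

We will use three standard facts about condensers.

1. Distance to the set of $k'$-sources is a convex function. So for integer $k$ it is enough to consider sources that are uniform on $2^k$ points.
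2. For a distribution on at least $2^{k'}$ points, this distance is at most the total mass of the points of probability greater than $2^{-k'}$.
3. A $(k\to k',\varepsilon)$-condenser followed by a $(k'\to k'',\varepsilon')$-condenser is a $(k\to k'',\varepsilon+\varepsilon')$-condenser. The degrees multiply.

**Corollary 5.** *Fix $\alpha,\varepsilon\in(0,1)$. For all positive integers $k\le n$ and $t\le b$ there is an explicit $(k\to(1-\alpha)k,\varepsilon)$-condenser with*

$$D=O(2^tn/k),\qquad r=O\big((k+\log n)(\log n)/t\big),$$

*where $D$ is a power of two.*

*Proof.* Choose a constant $\rho\in(0,1/2]$ with $H(\rho)\le\alpha\varepsilon$. Let $D$ be the least power of two that is at least $\tau/(k\rho)$. Let $|A|=2^k$. By (9) and Markov's inequality, for all but an $\varepsilon$ fraction of the pairs $(i,f)$, at most $2^{\alpha k}$ messages of $A$ have $i$'th symbol $C_i(f)$. Facts 1 and 2 complete the proof. □

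For $t=1$ and $k\ge\log n$, this code has rate $n/(Dr)=\Omega(1/\log n)$.

## 4 Extractors with near-optimal seed length

Corollary 5 leaves a source with entropy rate $\Omega(1/\log n)$. We now raise this rate to a constant while keeping nearly all the entropy. We use three published results.

**Lemma 6** ([4, 3]; see [29] for this form). *There is an absolute constant $\eta\in(0,1/2)$ such that the following holds for every prime $p$ and every $M\le2^p$. Between at most $M$ points and at most $M$ lines in the plane over $\mathbb F_{2^p}$ there are $O(M^{3/2-\eta})$ incidences.*

**Lemma 7** ([14]). *Let $Q$ be a power of two, and let $N,h,\mu$ be positive integers. There is an explicit map $\Gamma:\mathbb F_Q^N\times\mathbb F_Q\to\mathbb F_Q^{\mu+1}$ such that $|\Gamma(P\times\mathbb F_Q)|\ge(Q-Nh\mu)|P|$ whenever $|P|\le h^\mu$.*

**Lemma 8** ([29]). *For all constants $\alpha,\delta,\varepsilon>0$ and all large $N$, there is an explicit strong $(\delta N,\varepsilon)$-extractor on $N$ bits with seed length $\log N+O(1)$ and output length at least $(1-\alpha)\delta N$.*

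### 4.1 Finding one good row

Our first goal is a short list of maps, called *rows*, such that every large set has a large image under at least one of them. The next lemma achieves this but loses most of the entropy. It is Zuckerman's version [29] of the somewhere condenser of [1]. We include a proof because we need it for subconstant entropy rates.

**Lemma 9.** *There is an absolute constant $C_0$ with the following property. Let $g\le N$ be positive integers, let $\lambda=2N/g$, and suppose $g\ge\lambda^{C_0}$. Then there is an explicit family of at most $\lambda^{C_0}$ maps $S:\{0,1\}^N\to\{0,1\}^d$, where $g/\lambda^{C_0}\le d\le2g$, such that every set $B$ with $|B|\ge2^g$ has $|S(B)|\ge2^{d/2}$ for some $S$ in the family.*

*Proof.* Say that a set of $N'$-bit strings has rate $\delta$ if it has at least $2^{\delta N'}$ elements. Let $p$ be the least prime with $3p\ge N'$. Pad each string to a triple $(x,y,z)\in\mathbb F_{2^p}^3$. Map it to the point $(x,xy+z)$, and also to the line with slope $y$ and intercept $z$. Each of these has $2p$ bits, and distinct strings give distinct incidences.

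Take a set of rate $\delta$, and let $M$ be the size of its larger image. Either $M>2^p$, or Lemma 6 gives $2^{\delta N'}=O(M^{3/2-\eta})$. If $\delta N'$ exceeds a suitable absolute constant, then $3p\le(1+\eta/10)N'$ by the prime number theorem. In either case the larger image then has rate at least $\min\{1/2,(1+\eta/4)\delta\}$.

Start from $\delta=g/N$, and repeat this step on all the maps obtained so far until the guaranteed rate reaches $1/2$. This takes $T=O(\log\lambda)$ rounds and produces $2^T$ maps, with outputs of a common length $d\ge(2/3)^TN$. Throughout, $\delta N'\ge(2/3)^Tg$, which is large enough if $C_0$ is. Finally, applying the conclusion to a set of size $2^g$ shows that $d\le2g$. □

To keep the entropy, we use the output of Lemma 9 as an imperfect seed for hashing a prefix of the input. Trying all prefixes goes back to Ta-Shma [24]. Condensing with a seed taken from the source itself appears in [9].

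**Lemma 10.** *Fix $\alpha\in(0,1)$. There is a constant $C_1$ such that the following holds for all integers $L\ge2$ and $k\ge L^{C_1}$, with $g=\lfloor\alpha k/5\rfloor$. There is an explicit family of at most $L^{C_1}$ rows $R:\{0,1\}^{kL}\to\{0,1\}^{9k}$ such that every set $A$ with $|A|\ge2^{k-g}$ has $|R(A)|\ge2^{k-4g}$ for some row $R$.*

*Proof.* Put $N=kL$. Let $\mathcal S$ be the family from Lemma 9, where $\lambda=O(L)$. Cut the input into $\nu=\lceil N/g\rceil$ consecutive blocks of at most $g$ bits. For $C_1$ large enough, Lemma 9 applies, and

$$\nu|\mathcal S|\le\min\{L^{C_1},2^g\},\qquad d\ge\sqrt k\ge4\log(2Nk).$$

Take $\Gamma$ from Lemma 7 with $Q=2^d$, $h=2^{\lfloor d/4\rfloor}$ and $\mu=\lceil k/\lfloor d/4\rfloor\rceil$. Then $h^\mu\ge2^k$ and $Nh\mu\le2^{d/2}/2$. The output of $\Gamma$ has $(\mu+1)d\le8k+2d\le9k$ bits.

For $0\le j<\nu$, let $x_{\le j}$ be the first $j$ blocks of $x$, padded with zeros to a vector in $\mathbb F_Q^N$. The rows are

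$$R_{j,S}(x)=\Gamma\big(x_{\le j},\,S(x)\big),\qquad 0\le j<\nu,\quad S\in\mathcal S.$$

Let $|A|\ge2^{k-g}$. For a prefix $v$ consisting of whole blocks, let $A_v$ be the set of elements of $A$ that extend $v$. Call $v$ *heavy* if $|A_v|\ge2^g$. The empty prefix is heavy, and no complete string is.

Assign each $x\in A$ to its longest heavy prefix. A prefix receives at most $2^{2g}$ elements: there are at most $2^g$ choices for the next block, and the extended prefix is not heavy. So there are at least $2^{k-3g}$ heavy prefixes.

Each heavy $v$ has $|S(A_v)|\ge2^{d/2}$ for some $S\in\mathcal S$. By the pigeonhole principle, there is a set $P$ of exactly $2^{k-4g}$ heavy prefixes that share both their number of blocks $j$ and this map $S$.

The $Q|P|$ pairs in $P\times\mathbb F_Q$ have at least $(Q-2^{d/2}/2)|P|$ distinct images under $\Gamma$. Discard the pairs $(v,z)$ with $z\notin S(A_v)$. There are at most $(Q-2^{d/2})|P|$ of them, so at least $2^{d/2}|P|/2\ge|P|$ images remain. All of these lie in $R_{j,S}(A)$. □

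### 4.2 Merging the rows

Following Dvir and Wigderson [11], we pass a curve through the rows and output a random point on it. The analyses in [11, 10] assume that one row is uniform. Lemma 2 lets us assume only that one row is injective.

**Lemma 11.** *Fix $\alpha,\varepsilon\in(0,1)$. There is a constant $C_2$ such that, for all integers $L\ge2$ and $k\ge L^{C_2}$, there is an explicit $(k\to(1-\alpha)k,\varepsilon)$-condenser from $kL$ bits to $20k$ bits. Its degree is a power of two and is at most $L^{C_2}$.*

*Proof.* Let $R_1,\dots,R_\Lambda$ be the rows of Lemma 10, and let $g=\lfloor\alpha k/5\rfloor$. Choose an integer constant $c_0\ge1$ with $100H(2^{-c_0})\le\alpha\varepsilon/2$. Put $t=\lceil\log\Lambda\rceil+c_0$. For $C_2$ large enough, we have $t\le k$, $g\ge\alpha k/10$, $2^{-g}\le\varepsilon/2$ and $2^{2t}\le L^{C_2}$.

Let $\mathbb F=\mathbb F_{2^{2t}}$. Fix distinct $z_1,\dots,z_\Lambda\in\mathbb F$, and identify $t$-bit strings with a subset $G\subseteq\mathbb F$ of size $2^t$. View each row as taking values in $G^\mu$, where $\mu=\lceil9k/t\rceil$. Let $P_x\in\mathbb F[X]^\mu$ be the vector of polynomials of degree less than $\Lambda$ with $P_x(z_j)=R_j(x)$ for all $j$. On seed $z\in\mathbb F$, the condenser outputs $P_x(z)$. This has $2t\mu\le20k$ bits, which we pad to $20k$.

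First suppose the source is uniform on a set $A$ of size $2^{k-4g}$ on which some $R_j$ is injective. Associate with $x\in A$ the polynomials

$$(P_{x,l})^{2^e},\qquad 1\le l\le\mu,\quad 0\le e<t.$$

There are $\kappa=t\mu\le10k$ of them, each of degree at most $\Lambda2^t$. At $X=z_j$, their multilinear monomials are all the monomials of individual degree less than $2^t$ in the coordinates of $R_j(x)$. These monomials span all functions on $G^\mu$, and the points $R_j(x)$ are distinct. So the family is separating.

Apply (6) with $Z=\mathbb F$ and $\rho=2^{-c_0}$. The classes at $z$ are exactly the fibers of $x\mapsto P_x(z)$. By Markov's inequality, a uniform pair $(z,x)$ has a fiber larger than $2^g$ with probability at most

$$\frac{10k\,H(2^{-c_0})}{g}\le\frac\varepsilon2.$$

Thus, on average over $z$, the output is within $\varepsilon/2$ of a $(k-5g)$-source.

Now let the source be uniform on an arbitrary set of size $2^k$. By Lemma 10, we can keep removing subsets of size $2^{k-4g}$ on which some row is injective, until fewer than $2^{k-g}$ elements are left. Apart from mass $2^{-g}\le\varepsilon/2$, the source is therefore a convex combination of sources of the first kind. The lemma follows by convexity, since $5g\le\alpha k$. □

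Putting the two condensers in front of Lemma 8 gives our main result.

**Theorem 12** (Main). *For all constants $\alpha,\varepsilon\in(0,1)$ there is a constant $k_0$ such that, for all integers $k_0\le k\le n$, there is an explicit strong $(k,\varepsilon)$-extractor on $n$ bits with seed length $\log n+O(\log\log n)$ and output length at least $(1-\alpha)k$.*

*Proof.* We compose three maps, each with error $\varepsilon/3$ and loss parameter $\alpha'=\alpha/4$. Let $k_1=\lfloor(1-\alpha')k\rfloor$ and $k_2=\lfloor(1-\alpha')k_1\rfloor$. Inputs are padded with zeros where necessary.

First apply Corollary 5 with $t=1$. This has degree $O(n/k)$ and gives min-entropy $k_1$ on $N_1=O((k+\log n)\log n)$ bits. Fix an integer $L=\Theta(\log n)$ such that $N_1\le k_1L$ whenever $k\ge\log n$.

If $k\ge\log n$ and $k_1\ge L^{C_2}$, apply Lemma 11. This has degree $(\log n)^{O(1)}$ and gives min-entropy $k_2$ on $20k_1$ bits. The entropy rate is now bounded below by a constant, so Lemma 8 applies, with degree $O(k)$. The total degree is

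$$O(n/k)\cdot(\log n)^{O(1)}\cdot O(k)=n(\log n)^{O(1)}.$$

Otherwise $k$ and $N_1$ are both $(\log n)^{O(1)}$. Apply Corollary 5 again, to inputs of length $N_1$ and with the largest permitted $t$. This has degree $(\log n)^{O(1)}$ and gives min-entropy $k_2$ on $O(k+\log\log n)$ bits. If $k\ge\log\log n$, finish with Lemma 8. If not, finish with the leftover hash lemma [27, Chapter 6], which extracts $k_2-O(1)$ bits with seed length $O(\log\log n)$. The total degree is again $n(\log n)^{O(1)}$.

In every case the output has at least $(1-\alpha')^3k-O(1)$ bits. This is at least $(1-\alpha)k$ when $k_0$ is large enough. □

## 5 Some remarks

We close by discussing algorithms and the gaps that remain.

### 5.1 Finding the list

The codes of Definition 2 can be list recovered by the usual two steps of interpolation and root-finding [21, 14]. Suppose each position has $\ell$ candidates, and we want all messages consistent with at least $\sigma D$ of these lists. Assume that $D\ge2\tau/\sigma$ and that $K=\lfloor2\ell/\sigma\rfloor+1$ is at most $2^k$.

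We look for a nonzero polynomial over $\mathbb F$ of the form

$$Q(X,Y)=\sum_{e<K}A_e(X)\prod_{u:\ \text{bit }u\text{ of }e\text{ is }1}Y_u,\qquad\deg A_e<\sigma mD/2.$$

By Lemma 1, each candidate at position $i$ prescribes values for the $Y_u$ at every $z\in Z_i$, and we require $Q$ to vanish there. This imposes at most $mD\ell$ linear conditions, which is fewer than the number of unknowns.

For a consistent message $f$, the polynomial $Q(X,g_f(X))$ has at least $\sigma mD$ roots. Its degree is less than $\sigma mD/2+k\Delta\le\sigma mD$, so it is zero. Take an irreducible factor of $E$ over $\mathbb F$, divide $Q$ by the largest possible power of it, and reduce modulo that factor. Then $f$ is a root of the nonzero polynomial $\sum_eA_eT^e$. We thus find a list of at most $2\ell/\sigma$ messages in time $\mathrm{poly}(n,D,\ell)$.

### 5.2 The remaining logarithm

Among linear codes, Corollary 4 is nearly optimal for its symbol length. Any $\lfloor(n-1)/r\rfloor$ linear maps to $r$ bits have a common nonzero kernel vector. Choose such a vector for each of $k$ disjoint groups of positions. The span of these vectors has at most $2^k$ elements, and it shrinks by at least half at each of those positions. For $\varepsilon<1/2$, a linear lossless expander therefore needs

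$$D\ge \frac{k\lfloor(n-1)/r\rfloor}{2\varepsilon}.$$

This is $\Omega(n/(\varepsilon\log n))$ when $r=O(k\log n)$ and $r<n$. Our expanders do not, however, reach the symbol length $(1+\beta)k+O(\log D)$ that [14] obtains with larger degree.

The $O(\log\log n)$ term in Theorem 12 comes from the factor $\log n$ in our symbol length. An explicit condenser of degree $O(n/k)$ with $O(k)$-bit symbols and output entropy $\Omega(k)$ would combine with Lemma 8 to give seed length $\log n+O(1)$. We do not know whether folded Reed-Solomon codes or derivative codes have this property without any added powers.

## References

[1] B. Barak, G. Kindler, R. Shaltiel, B. Sudakov, and A. Wigderson. Simulating independence: new constructions of condensers, Ramsey graphs, dispersers, and extractors. *J. ACM*, 2010.

[2] E. Bombieri and J. Pila. The number of integral points on arcs and ovals. *Duke Math. J.*, 1989.

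[3] J. Bourgain, A. Glibichuk, and S. Konyagin. Estimates for the number of sums and products and for exponential sums in fields of prime order. *J. London Math. Soc.*, 2006.

[4] J. Bourgain, N. Katz, and T. Tao. A sum-product estimate in finite fields, and applications. *Geom. Funct. Anal.*, 2004.

[5] J. Brakensiek, Y. Chen, M. Dhar, and Z. Zhang. Combinatorial bounds for list recovery via discrete Brascamp-Lieb inequalities. Preprint, 2025.

[6] J. Brakensiek, Y. Chen, A. Putterman, Z. Zhang, and K. Z. Zheng. Algorithmic list decoding of Reed-Solomon codes up to capacity. arXiv:2609.08005, 2026.

[7] Y. Chen and Z. Zhang. Explicit folded Reed-Solomon and multiplicity codes achieve relaxed generalized Singleton bounds. *STOC*, 2025.

[8] M. Cheraghchi. *Applications of Derandomization Theory in Coding*. PhD thesis, EPFL, 2010.

[9] D. Doron, D. Moshkovitz, J. Oh, and D. Zuckerman. Almost Chor-Goldreich sources and adversarial random walks. *STOC*, 2023.

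[10] Z. Dvir, S. Kopparty, S. Saraf, and M. Sudan. Extensions to the method of multiplicities, with applications to Kakeya sets and mergers. *SIAM J. Comput.*, 2013.

[11] Z. Dvir and A. Wigderson. Kakeya sets, new mergers, and old extractors. *SIAM J. Comput.*, 2011.

[12] V. Guruswami and S. Kopparty. Explicit subspace designs. *Combinatorica*, 2016.

[13] V. Guruswami and A. Rudra. Explicit codes achieving list decoding capacity: error-correction with optimal redundancy. *IEEE Trans. Inf. Theory*, 2008.

[14] V. Guruswami, C. Umans, and S. Vadhan. Unbalanced expanders and randomness extractors from Parvaresh-Vardy codes. *J. ACM*, 2009.

[15] V. Guruswami and C. Wang. Optimal rate list decoding via derivative codes. *RANDOM*, 2011.

[16] F. G. Jeronimo. Algorithmic list decoding at capacity and optimal proximity gaps for Reed-Solomon codes. arXiv:2609.05870, 2026.

[17] I. Kalev and A. Ta-Shma. Unbalanced expanders from multiplicity codes. *RANDOM*, 2022.

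[18] S. Kopparty, N. Ron-Zewi, S. Saraf, and M. Wootters. Improved list decoding of folded Reed-Solomon and multiplicity codes. *SIAM J. Comput.*, 2023.

[19] C.-J. Lu, O. Reingold, S. Vadhan, and A. Wigderson. Extractors: optimal up to constant factors. *STOC*, 2003.

[20] N. Nisan and D. Zuckerman. Randomness is linear in space. *J. Comput. Syst. Sci.*, 1996.

[21] F. Parvaresh and A. Vardy. Correcting errors beyond the Guruswami-Sudan radius in polynomial time. *FOCS*, 2005.

[22] J. Radhakrishnan and A. Ta-Shma. Bounds for dispersers, extractors, and depth-two superconcentrators. *SIAM J. Discrete Math.*, 2000.

[23] R. Shaltiel and C. Umans. Simple extractors for all min-entropies and a new pseudorandom generator. *J. ACM*, 2005.

[24] A. Ta-Shma. On extracting randomness from weak random sources. *STOC*, 1996.

[25] A. Ta-Shma and C. Umans. Better condensers and new extractors from Parvaresh-Vardy codes. *CCC*, 2012.

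[26] A. Ta-Shma, D. Zuckerman, and S. Safra. Extractors from Reed-Muller codes. *J. Comput. Syst. Sci.*, 2006.

[27] S. Vadhan. *Pseudorandomness*. Foundations and Trends in Theoretical Computer Science, 2012.

[28] Z. Xun and D. Zuckerman. Near-optimal averaging samplers and matrix samplers. *CCC*, 2025.

[29] D. Zuckerman. Linear degree extractors and the inapproximability of Max Clique and Chromatic Number. *Theory of Computing*, 2007.
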